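\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\title{The critical cycle length for cycle-complete Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L=\log n/\log\log n$. Keevash, Long and Skokan proved that
$r(C_\ell,K_n)=(\ell-1)(n-1)+1$ for $\ell\ge CL$, with an unspecified constant $C$, and that this fails for $\ell\le(1-o(1))L$. We prove the formula for $\ell\ge(3+o(1))L$, and show that it fails for all $\ell\le(5/3-o(1))L$ and all odd $\ell\le(2-o(1))L$.

We also find asymptotically the length at which the order of magnitude changes: $r(C_\ell,K_n)=O_\eps(\ell n)$ for $\ell\ge(2+\eps)L$, and the constant $2$ is best possible. The construction behind this gives $r(C_\ell,K_n)\ge n^{1+2/\ell-o(1)}$ for every fixed odd $\ell$.
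\end{abstract}

\section{Introduction}

The Ramsey number $r(G,H)$ is the least $N$ for which one cannot colour the edges of $K_N$ red and blue while avoiding both a red $G$ and a blue $H$. Its growth depends on how dense the two graphs are. It is exponential for two large cliques, has order $n^2/\log n$ for a triangle against $K_n$ \cite{AKS,Kim}, and can often be found exactly when one graph is large and sparse. The numbers $r(C_\ell,K_n)$ pass from the second kind of behaviour to the third as $\ell$ increases. This paper is about where that happens.

A union of $n-1$ disjoint copies of $K_{\ell-1}$ shows that $r(C_\ell,K_n)>(\ell-1)(n-1)$. The equality
\begin{equation}\label{eq}
r(C_\ell,K_n)=(\ell-1)(n-1)+1
\end{equation}
was proved by Bondy and Erd\H os \cite{BE} for $\ell\ge n^2-2$ and by Nikiforov \cite{Nik} for $\ell\ge4n+2$. Erd\H os, Faudree, Rousseau and Schelp \cite{EFRS} conjectured it for all $\ell\ge n\ge3$ except $\ell=n=3$. Their conjecture was recently proved in full by OpenAI \cite{OAI}, and a shorter proof was given by Chen, Zhang and Zhang \cite{CZZ}. Kuang and Wang \cite{KW} obtained the analogue of \eqref{eq} for any graph $H$ in place of $K_n$, when $\ell$ is at least a constant times the order of $H$.

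Erd\H os, Faudree, Rousseau and Schelp also asked for the critical length at which \eqref{eq} starts to hold. Write $L=\log n/\log\log n$. Keevash, Long and Skokan \cite{KLS} proved \eqref{eq} for $\ell\ge CL$, where $C$ is a large absolute constant. They also showed that
\begin{equation}\label{kls}
r(C_\ell,K_n)>n\log n\quad\text{for }3\le\ell\le(1-\eps)L\text{ and }n\ge n_0(\eps).
\end{equation}
They suggested that some $C<20$ should be within reach, and that the finer behaviour might be related to the Moore bound. We know of no later improvement of either constant. Our main result gives $C=3+o(1)$.

\begin{thm}\label{main}
There is $c>0$ such that \eqref{eq} holds whenever $\ell\ge3$ and $1\le n\le(c\ell)^{\ell/3}$. In particular, it holds for $\ell\ge(3+\eps)L$ and $n\ge n_0(\eps)$.
\end{thm}

For the order of magnitude we obtain the sharp constant, by the next two results.

\begin{thm}\label{linear}
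Given $\eps>0$ there is $K$ such that $r(C_\ell,K_n)\le K\ell n$ for $\ell\ge(2+\eps)L$ and $n\ge n_0(\eps)$.
\end{thm}

\begin{thm}\label{odd}
Given $\eps>0$ there is $K$ such that $r(C_\ell,K_n)>n^{1+(2-\eps)/\ell}$ for all odd $\ell\ge3$ and all $n\ge K^\ell$.
\end{thm}

For odd $\ell\le(2-2\eps)L$ this lower bound is at least $n(\log n)^{1+\eps/2}$, which is much larger than $\ell n$. So the length beyond which $r(C_\ell,K_n)$ has order $\ell n$ is $(2+o(1))L$. The length beyond which \eqref{eq} holds lies between $(2-o(1))L$ and $(3+o(1))L$; we do not determine its constant.

\medskip\noindent\emph{Remark:}
Theorem \ref{odd} also improves the known lower bound for every fixed odd $\ell\ge7$. The previous exponents were $5/4$ for $\ell=7$, due to Conlon, Mattheus, Mubayi and Verstra\"ete \cite{CMMV}, and $1+1/(\ell-2)+\Theta(\ell^{-2})$ for $\ell>7$, due to Campos, Jenssen, Michelen, Pfender and Sahasrabudhe \cite{CJMPS}. The exponent in the upper bound \cite{EFRS} is $1+2/(\ell-1)$.

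\medskip
Our last result covers even cycles too. Its proof explains where the constant $3$ comes from (see Section \ref{sec:end}).

\begin{thm}\label{even}
Given $\eps>0$, we have $r(C_\ell,K_n)\ge(3/2-\eps)\ell n$ for $3\le\ell\le(5/3-\eps)L$ and $n\ge n_0(\eps)$.
\end{thm}

The proof of Theorem \ref{main} follows the plan of \cite{KLS}: find dense pieces, assemble them into hubs, prove a stability result, and absorb short paths into almost cliques. However, we can no longer afford to lose a constant factor in the rate at which balls grow, so each step needs a new argument. The constant $3$ appears because balls are shown to grow by a factor of order $\ell^2$ in every three steps.

After the preliminaries, we prove the lower bounds in Section \ref{sec:low}. Section \ref{sec:dense} finds the dense pieces and proves Theorem \ref{linear}. Section \ref{sec:stab} contains the stability result, and Section \ref{sec:up} completes the proof of Theorem \ref{main}. The upper bounds do not depend on Section \ref{sec:low}.

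\section{Preliminaries}

We first fix notation and list the classical results that we need. We then prove two lemmas on breadth first search.

\subsection{Notation}

For a nonempty vertex set $S$ in a graph $G$, write $\alpha(S)=\alpha(G[S])$ and call $\theta(S)=|S|/\alpha(S)$ the \emph{ratio} of $S$. We put $\theta(G)=\theta(V(G))$. The set $N[S]$ consists of $S$ and all its neighbours. The length of a path is its number of edges. A trail is a walk with no repeated edge. Logarithms are to base $2$.

\subsection{Tools}

\begin{thm}\label{tools}
Let $G$ be a graph with $v$ vertices and average degree $d$.
\begin{enumerate}[(i)]
\item (Tur\'an) We have $\theta(G)\le d+1$.
\item (Erd\H os and Gallai \cite{EG}) If $d>k-1$, then $G$ has a path of length $k$.
\item (Mader \cite{Mad}) If $d\ge4k$, then $G$ has a $k$-connected subgraph.
\item (Chv\'atal and Erd\H os \cite{CE}) If $G$ is $(\alpha(G)+1)$-connected, then any two vertices are the ends of a Hamilton path.
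\item (P\'osa \cite{Po1}) If $v\ge3$ and $\delta(G)\ge(v+k)/2$, then every matching with $k$ edges lies on a Hamilton cycle.
\item (Haxell \cite{Hax}) If $V(G)$ is partitioned into nonempty classes of size at least $2\Delta(G)$, then some independent set meets every class.
\item (Bondy and Simonovits; see \cite{Ver}) Suppose $G$ is a cycle with one chord and is not bipartite. For every partition of $V(G)$ into two nonempty parts and every $1\le k<v$, some path of length $k$ has one end in each part.
\end{enumerate}
\end{thm}

\begin{thm}[Nash-Williams \cite{NW}, Jaeger \cite{Jae}]\label{trees}
A multigraph is a union of two forests if and only if every nonempty vertex set $Z$ spans at most $2|Z|-2$ edges. A multigraph with two edge-disjoint spanning trees has a closed trail visiting every vertex.
\end{thm}

\subsection{Breadth first search}

The following observation is standard in this area; compare \cite{EFRS,CZZ}.

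\begin{lem}\label{expand}
If $\theta(S)\ge\theta$, then $S$ has a nonempty subset $S_0$ such that $|N[Y]\cap S_0|\ge\theta\alpha(Y)$ for all nonempty $Y\subset S_0$.
\end{lem}

\begin{proof}
Take a minimal nonempty $S_0\subset S$ with ratio at least $\theta$. Let $I$ be a largest independent subset of $Y$. By minimality, $|S_0\sm N[I]|\le\theta(\alpha(S_0)-|I|)$. Subtract this from $|S_0|\ge\theta\alpha(S_0)$.
\end{proof}

\begin{lem}\label{layer}
Let $\gamma\ge2$. Every nonempty vertex set $S$ has a subset $S'$ with $\theta(S')\ge\theta(S)/2\gamma$, any two vertices of which are joined by a path of even length at most $2\log_\gamma|S|$ with interior in $S\sm S'$.
\end{lem}

\begin{proof}
Take $S_0$ from Lemma \ref{expand} with $\theta=\theta(S)$. Let $B_j$ be the ball of radius $j$ in $G[S_0]$ about some vertex. Choose the first $j$ with $|B_{j+1}|\le\gamma|B_j|$, so that $j\le\log_\gamma|S|$. The last layer $S'$ of $B_j$ has $|S'|\ge|B_j|/2$ and $\theta\alpha(S')\le|B_{j+1}|\le2\gamma|S'|$. A breadth first search tree supplies the paths.
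\end{proof}

\section{The lower bounds}\label{sec:low}

The first three subsections prove Theorem \ref{odd}, and the fourth proves Theorem \ref{even}.

For Theorem \ref{odd} we start from an expander with an element far from the identity, in the spirit of Alon's construction \cite{Alon}. Our vertices are high-dimensional boxes in this expander, and we look only at the corners indexed by a code. The idea of indexing corners of a cubical complex by a Hadamard code comes from the lossless expanders of Hsieh, Lubotzky, Mohanty, Reiner and Zhang \cite{HLMRZ}. We use a direct sum of many such codes, which essentially squares the eigenvalue bound on the density of an independent set. The final sampling step is as in \cite{AR,MV}.

\subsection{Box systems}

We write $|c|$ for the weight of $c\in\mb F_2^M$, and $S^j$ for the set of products of $j$ elements of $S$.

\begin{dfn}
An \emph{$(M,\lambda,\rho)$-box system} consists of a finite group $X$, a central involution $\sigma\in X$, a set $S=S^{-1}\subset X$ containing $1$, a finite set $W=W_1\times\dots\times W_M$, and maps $g_c:W\to X$ for $c\in\mb F_2^M$, such that:
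\begin{enumerate}[(B1)]
\item $\sigma\notin S^{\rho-1}$;
\item $g_c(\omega)$ lies in $S^{|c|}$ and depends only on $\omega_c:=(\omega_j:c_j=1)$;
\item for each $c$ there is a permutation $\omega\mapsto\omega^c$ of $W$ with $g_c(\omega)g_e(\omega^c)=g_{c+e}(\omega)$ for all $e$;
\item the operator $P_c\varphi(x)=\mb E_\omega\varphi(xg_c(\omega))$ has $L^2$ norm at most $\lambda^{|c|}$ on functions of mean zero.
\end{enumerate}
\end{dfn}

\begin{lem}\label{box}
Let $q>M$ be a power of $2$, let $k$ be prime and let $\rho\ge2$. There is an $(M,k^2q^{1-k},\rho)$-box system with $|X|\le q^{k\rho}$.
\end{lem}

We prove this in Section \ref{sec:alg}, using a deep theorem on automorphic forms.

\medskip\noindent\emph{Remark:}
For fixed $\ell$ an elementary system is enough. With $q$ a power of $2$, take $X=\mb F_q^\rho$ and $\sigma=(0,\dots,0,1)$. Let $S$ consist of the vectors $a(1,b,\dots,b^{\rho-1})$, indexed by $(a,b)\in W_j=\mb F_q^2$. Let $g_c(\omega)$ be the sum of the vectors indexed by $\omega_c$, and let $\omega^c=\omega$. Then (B1) holds because any $\rho-1$ points are roots of a monic polynomial of degree $\rho-1$. Also (B4) holds with $\lambda=\rho/q$, because a nonzero polynomial of degree less than $\rho$ has fewer than $\rho$ roots. For fixed $\ell$ and large $n$, this system can replace Lemma \ref{box} in the proof below, with $q$ in the role of $q^k$.

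\subsection{Odd cycles}

Fix a box system with $M=m(2s-1)$, where $s$ is a power of $2$. A \emph{box} is an element $\xi=(x,\omega)$ of $\Omega=X\times W$, and its \emph{corners} are $\phi_c(\xi)=xg_c(\omega)$.

The binary simplex code of length $2s-1$ is a linear code with $2s$ words. Each nonzero word has weight $s$, and each coordinate is nonzero in $s$ words. Let $\mc C\subset\mb F_2^M$ be the direct sum of $m$ copies, so all its words have weight at most $ms$. Let $\mc E\subset\mc C$ consist of the words that are nonzero in exactly one copy. These have weight $s$, and a uniformly random $e\in\mc E$ has $e_j=1$ with probability $s/M$ for each $j$.

\begin{lem}\label{entropy}
For $c\in\mc C$ let $Y_c\subset X$ satisfy $|Y_c|\le\lambda^s|X|$. Then the set $I$ of boxes with $\phi_c(\xi)\in Y_c$ for all $c\in\mc C$ has $|I|\le(2\lambda^s)^{M/s}|\Omega|$.
\end{lem}

\begin{proof}
Assume $I$ is nonempty. For a function $\psi$ on $\Omega$, let $\Delta(\psi)$ be the relative entropy of the law of $\psi$ on a uniform element of $I$ with respect to its law on a uniform element of $\Omega$. By (B3), the permutation $(x,\omega)\mapsto(xg_c(\omega),\omega^c)$ of $\Omega$ translates the labels of the corners by $c$. So we may assume that $c=0$ minimises $\Delta(\phi_c)$ over $\mc C$.

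Let $(x,\omega)$ be uniform in $I$. Shearer's inequality \cite{CGFS} gives $\mb E_{e\in\mc E}H(\omega_e\mid x)\ge\frac sMH(\omega\mid x)$. Since
$\Delta(x,\omega_e)-\Delta(x)=\sum_{j:e_j=1}\log|W_j|-H(\omega_e\mid x)$, some $e\in\mc E$ satisfies
\begin{equation}\label{sh}
\Delta(\phi_0,\phi_e)-\Delta(\phi_0)\le\Delta(x,\omega_e)-\Delta(x)\le\frac sM\log\frac{|\Omega|}{|I|}.
\end{equation}
The first inequality holds because $(\phi_0,\phi_e)$ is a function of $(x,\omega_e)$.

Let $f_0$ and $f_e$ be the densities of $\phi_0(x,\omega)$ and $\phi_e(x,\omega)$ with respect to the uniform measure on $X$. Their square roots have $L^2$ norm $1$ and, by Cauchy--Schwarz, mean at most $\lambda^{s/2}$. By (B4), the function $F=\sqrt{f_0(\phi_0)f_e(\phi_e)}$ therefore has mean at most $2\lambda^s$ on $\Omega$. Jensen's inequality gives $\mb E_I\log F\le\Delta(\phi_0,\phi_e)+\log\mb E_\Omega F$. Hence
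\[
\Delta(\phi_0)\le\tfrac12\big(\Delta(\phi_0)+\Delta(\phi_e)\big)=\mb E_I\log F\le\Delta(\phi_0,\phi_e)+\log(2\lambda^s).
\]
Together with \eqref{sh}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
Choose $m$ and $s$ so that $M/((m+2)s)>2-\eps/2$, and fix a power of two $q>M$. Put $\rho=\ell(m+2)s$, and let $k$ be the largest prime with $|\mc C|q^{k\rho}<n$. Take the box system of Lemma \ref{box}. Join two boxes $\xi,\xi'$ if $\phi_c(\xi)^{-1}\phi_c(\xi')\in\sigma S^s$ for some $c\in\mc C$.

For $c,c'\in\mc C$ we have $\phi_c(\xi)^{-1}\phi_{c'}(\xi)=g_{c+c'}(\omega^c)\in S^{ms}$. So a closed walk of length $j$ expresses $1$ as a product of $j$ elements of $\sigma S^s$ and $j$ elements of $S^{ms}$. If $j\le\ell$ is odd, this gives $\sigma\in S^{j(m+1)s}$, contrary to (B1). Thus there is no odd closed walk of length at most $\ell$, and in particular no loop.

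Let $I$ be independent, and suppose $Y=\phi_c(I)$ has density $\beta>\lambda^s$ for some $c\in\mc C$. For $e\in\mc E$, (B4) gives $\langle1_Y,P_e1_{Y\sigma}\rangle\ge\beta^2-\lambda^s\beta>0$. Then $y^{-1}y'\in\sigma S^s$ for some $y,y'\in Y$, which is impossible. So every independent set lies in one of the sets of Lemma \ref{entropy}. There are at most $2^{|\mc C||X|}<2^n$ of these, each of density at most $\delta=(2\lambda^s)^{M/s}$.

Sample $N=\lfloor n/6\delta\rfloor$ boxes independently, treating repetitions as distinct nonadjacent vertices. A given set of density at most $\delta$ receives $n$ or more samples with probability at most $\binom Nn\delta^n\le2^{-n}$. So some sample spans a $C_\ell$-free graph with no independent set of size $n$.

Finally, as $K\to\infty$ we have $k\to\infty$ and, by the prime number theorem, $q^k=n^{(1-o(1))/\rho}$ uniformly in $\ell$ and $n\ge K^\ell$. Hence $N/n=q^{(1-o(1))kM}\ge n^{(2-\eps)/\ell}$ for large $K$.
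\end{proof}

\subsection{A box system from a division algebra}\label{sec:alg}

We use the following form of the Ramanujan conjecture.

\begin{thm}\label{ram}
Let $\mb D$ be a central division algebra of prime degree $k$ over a global function field. Let $\pi$ be an irreducible unitary automorphic representation of $\mb D^\times$ that is not one-dimensional. Let $v$ be a place with residue field of order $q$ at which $\mb D$ splits and $\pi$ is unramified. Then $\pi_v$ is tempered. In particular, the Hecke operator that sums over sublattices of index $q$ acts on its spherical vector by a scalar of modulus at most $kq^{(k-1)/2}$.
\end{thm}

Indeed, Badulescu and Roche \cite[Theorem 3.2]{BR} transfer $\pi$ to a discrete representation of $GL_k$ with the same components at split places. This is cuspidal because $k$ is prime \cite{MW}, and so Lafforgue's theorem \cite{Laf} applies. The same deduction is used in \cite{LSV}. The algebra below is that of Cartwright and Steger \cite{CS}.

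\begin{proof}[Proof of Lemma \ref{box}]
Let $\mb K=\mb F_{q^k}$, let $\mc O=\mb K[z]$ be the skew polynomial ring with $za=a^qz$, and put $t=z^k$. The skew field of fractions $\mb D$ of $\mc O$ is central of degree $k$ over $\mb F_q(t)$. It splits at all places except $t=0,\infty$, and $\mc O$ is a maximal $\mb F_q[t]$-order. With subscripts denoting completions, put
\[
\mc K_i=(1+z^i\mc O_0)\times\prod_{v\ne0,\infty}\mc O_v^\times,\qquad U=\mc K_1/\mc K_{\rho+1}.
\]
Then $|U|=q^{k\rho}$. Every right ideal of $\mc O$ is principal and $\mc O^\times=\mb K^\times$, so:
\begin{equation}\label{class}
\text{each invertible finite adele of $\mb D$ is uniquely $g\kappa$, with $g\in\mb D^\times$ and $\kappa\in\mc K_1$.}
\end{equation}

Choose distinct $\nu_1,\dots,\nu_M\in\mb F_q^\times$, and let $v_j$ be the place $1-\nu_jt$. Let $\Lambda$ be the group of $g\in\mb D^\times$ that lie in $1+z\mc O_0$ and are units at all finite places other than $v_1,\dots,v_M$. It maps to $U$ by reduction modulo $z^{\rho+1}$. Identify $\mb D_{v_j}^\times/\mc O_{v_j}^\times$ with the set $\mc L_j$ of lattices in $k$-space over the local field at $v_j$, and let $o_j$ be the standard lattice. By \eqref{class}, $\Lambda$ acts simply transitively on $\prod_j\mc L_j$.

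Let $T_j$ be the set of elements $1-az$ where $a\in\mb K$ has norm $\nu_j$. There are $D=(q^k-1)/(q-1)$ of them, each with reduced norm $1-\nu_jt$. So they lie in $\Lambda$ and fix $o_i$ for $i\ne j$. As $u$ ranges over $T_j$, the lattices $uo_j$ and $u^{-1}o_j$ range over the $D$ sublattices and the $D$ superlattices of $o_j$ of index $q$.

Let $S$ be the image in $U$ of $\bigcup_jT_jT_j^{-1}$. Fix $b\in\mb K\sm\mb F_q$ and put $\sigma=1+(b^q-b)z^\rho$, which is a central involution of $U$. Let $X$ be generated by $S$ and $\sigma$. These generators are images of commutators of $\mb D^\times$. Indeed, $\sigma$ is the image of the commutator of $1+z$ and $1+bz^{\rho-1}$, and the elements of $T_j$ are conjugate under $\mb K^\times$ by Hilbert's Theorem 90.

\emph{Boxes.} Let $W_j$ be the set of walks $o_j\supset o'\subset o''$ in $\mc L_j$, where both inclusions have index $q$. Let $g_c(\omega)\in\Lambda$ be the element that takes $o_j$ to the end of $\omega_j$ if $c_j=1$, and fixes $o_j$ otherwise. Define $\omega^c$ by reversing the walks with $c_j=1$ and translating all $M$ walks by $g_c(\omega)^{-1}$. Comparing the images of each $o_j$ gives $g_c(\omega)g_e(\omega^c)=g_{c+e}(\omega)$, and it follows that $(\omega^c)^c=\omega$.

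Multiplying $g\in\Lambda$ on the right by $uu'^{-1}$, with $u,u'\in T_j$ independent and uniform, moves $go_j$ along a uniformly random such walk and fixes the other $go_i$. So for uniform $\omega$, the element $g_c(\omega)$ is distributed as a product of independent factors $uu'^{-1}$, one for each $j$ with $c_j=1$. Passing to $U$, we obtain (B2) and (B3).

\emph{Distance.} Suppose a product $g\in\Lambda$ of $w$ factors $uu'^{-1}$ has image $\sigma$. The polynomials in $\mc O$ of degree at most $w$ form a right $\mb K$-space of dimension $w+1$. Left divisibility by $u'$ is one linear condition. So there is a nonzero $f$ in this space such that $gf$ is a polynomial, necessarily of the same degree. Then $(g-1)f$ is a nonzero polynomial of degree at most $w$ that is divisible by $z^\rho$. Hence $w\ge\rho$, which is (B1).

\emph{Eigenvalues.} By \eqref{class}, functions $\varphi$ on $U$ correspond to automorphic forms $\Phi$ on $\mb D^\times$ that are right invariant under $\mb D_\infty^\times\mc K_{\rho+1}$, by the rule $\varphi(x)=\Phi(x^{-1})$. The Hecke operator at $v_j$ sums the right translates of $\Phi$ by $u\in T_j$, placed at $v_j$. Multiplying the argument on the left by the global element $u^{-1}$ shows that it corresponds to $DA_j$, where $A_j\varphi(x)=\mb E_{u\in T_j}\varphi(xu)$.

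Decompose $L^2(U)$ orthogonally according to irreducible automorphic representations. Each $A_j$ acts as a scalar on each summand. One-dimensional representations contribute characters of $U$ that are trivial on the images of commutators, and so on $X$. A function of mean zero on $X$, extended by zero, is orthogonal to these. On the other summands, Theorem \ref{ram} gives $\|A_jA_j^*\|\le k^2q^{k-1}/D^2\le k^2q^{1-k}$. Since $P_c$ is the product of the $A_jA_j^*$ with $c_j=1$, this proves (B4).
\end{proof}

\subsection{Two kinds of cliques}\label{sec:two}

\begin{proof}[Proof of Theorem \ref{even}]
By \eqref{kls} we may assume $\ell\ge L/2$, so $\ell$ is large. For any small fixed $\delta>0$, we construct a $C_\ell$-free graph of ratio at least $(3/2-5\delta)\ell$ on at most $\ell^{(3/5+4\delta)\ell}$ vertices. If $\delta$ is small in terms of $\eps$, this number of vertices is $o(n)$, and disjoint copies prove the theorem.

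\emph{A graph with few short cycles.} We use a variant of the trace argument of \cite{LPS}. Put $t=\lceil\log^2\ell\rceil$ and $m=\lceil(1/5+\delta)\ell\rceil$, and take a prime $q\in[t\ell,2t\ell]$. Let $A$ and $B$ be the groups of matrices $\left(\begin{smallmatrix}1&az\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$, with $a,b\in\mb F_q$. Let $H$ be the group they generate over $\mb F_q[z]/(z^m)$, so $|H|\le q^{3m}$. Joining $xA$ to $xB$ for each $x\in H$ gives a $q$-regular bipartite graph $\Gamma$, with parts $V_1,V_2$ of size $h=|H|/q$.

A $2j$-cycle through a given edge corresponds to an alternating product $g\in SL_2(\mb F_q[z])$ of $j$ nontrivial elements from each of $A$ and $B$, with $g=I+z^mE$ for a polynomial matrix $E$. By induction, the top entries of $g$ have degree $j$ and the bottom entries have degree $j-1$. In particular $A$ and $B$ generate a free product, so $g$ determines the cycle. From $\det g=1$ we get $\operatorname{tr}g-2=-z^{2m}\det E$. Hence $j\ge2m$ and $\deg\det E=j-2m$.

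The polynomials $E_{11}$ and $\det E$ determine $E_{22}$ and the nonzero product $E_{12}E_{21}$, which has at most $4^jq$ factorisations. So each edge lies on at most $4^jq^{2j-3m+3}$ cycles of length $2j$.

\emph{The construction.} Independently for each $v\in V_1$, choose $\ell-1$ disjoint $t$-sets of neighbours of $v$ at random. Make these sets the vertices of a clique $Q_v$. For each $w\in V_2$ take a new clique $R_w$ of size $\lfloor(\ell-1)/2\rfloor$, and join it completely to all the sets that contain $w$.

Call a $2j$-cycle of $\Gamma$ \emph{bad} if $2j+i\le\ell$, where $i$ counts its vertices $v\in V_1$ whose two neighbours on the cycle are not in a common set of $Q_v$. Two given neighbours are in a common set with probability at most $t/q$. So the expected number of bad cycles is at most
\[
qh\sum_{j\ge2m}\ \sum_{i\le\min(j,\ell-2j)}8^jq^{2j-3m+3}(t/q)^{j-i}\le h\ell^2(8t)^\ell q^{\ell-5m+4}=o(h).
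\]
For each bad cycle, delete $Q_v$ for one $v$ on it.

\emph{Cycles.} The graph is the union of the \emph{blocks} $Q_v$ and $N[R_w]$, to which we give costs $1$ and $2$ respectively. No block contains $C_\ell$, since $N[R_w]\sm R_w$ is independent and $2|R_w|<\ell$. An $\ell$-cycle would therefore give a cyclic sequence of at least two distinct blocks, with consecutive blocks meeting at distinct vertices, of total cost at most $\ell$. Take such a sequence of least cost. If two meeting vertices lie in one $Q_v$, then $Q_v$ is the block between them, as otherwise we could take a shortcut through $Q_v$. So the sequence projects to a bad cycle, a contradiction.

\emph{Independent sets.} Given $Z\subset V_2$, call $v\in V_1$ \emph{rich} if it has at least $\delta q$ neighbours in $Z$. At least $|Z|-\delta h$ vertices are rich. For rich $v$, some set in $Q_v$ misses $Z$ with probability at most $\ell(1-\delta)^t\le1/\ell$. With probability at least $1-4^h\ell^{-\delta h}$, for every $Z$ this happens for at most $\delta h$ rich vertices.

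Given an independent set, let $Z$ index the cliques $R_w$ that it meets. It then meets at most $h-|Z|+2\delta h$ of the $Q_v$, and so has size at most $(1+2\delta)h$. The graph has $(3/2-o(1))\ell h\le2\ell q^{3m}$ vertices, so it has the required properties.
\end{proof}

\section{Dense subgraphs}\label{sec:dense}

In this section we show that a large ratio is always witnessed, up to a constant factor, by at most $\ell$ vertices.

\begin{prop}\label{dense}
Given $\eps\in(0,1/2)$ there is $K$ such that the following holds for large $\ell$. Suppose $G$ is $C_\ell$-free, has $N\le\ell^{(1/2-\eps)\ell}$ vertices, and has $\theta(G)\ge\ell^{1-\eps/4}$. Then some set $Q$ of at most $\ell$ vertices has $\theta(Q)\ge\theta(G)/K$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{linear}]
For some $\delta=\delta(\eps)>0$ we have $n\le\ell^{(1/2-2\delta)\ell}$. Take an integer $K$ from Proposition \ref{dense} for $\delta$. A $C_\ell$-free graph on $K\ell n$ vertices with independence number less than $n$ would contain $Q$ with $\theta(Q)>\ell\ge|Q|$, which is impossible.
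\end{proof}

For the rest of the section, fix $G$ as in Proposition \ref{dense}, and put $R=(1/2-\eps/3)\ell$ and $\Delta=4\ell^{1-3\eps/4}$. We cut a positive proportion of $G$ into cells, fill the cells with gadgets that can adjust the length of a cycle, and then merge the gadgets into clusters.

\subsection{Cells}

We use the exponential shifts of Miller, Peng and Xu \cite{MPX}.

\begin{lem}\label{cells}
There is a set $W$ of at least $\eps N/20$ vertices, partitioned into \emph{cells}, such that:
\begin{enumerate}[(i)]
\item for each cell $S$ there are a vertex $c$ and $j\le R$ such that the distance in $G$ from $c$ is exactly $j$ on $S$, and is at least $j$ on $N[S]\cap W$;
\item each vertex of $W$ lies in $N[S]$ for at most $\Delta$ cells $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\gamma=\ell^{1-\eps}$ and $\beta=\eps/4$. Give each vertex $c$ an independent random shift $\xi_c\ge0$ with $\mb P(\xi_c\ge x)=\gamma^{-x}$. Since $N\gamma^{-R}=o(1)$, with high probability all shifts are at most $R$. Let $\phi(v)=\max_c(\xi_c-d(v,c))$, attained at $c(v)$. Then $\phi\ge0$, and $\phi$ changes by at most $1$ along an edge.

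Call $c$ \emph{close} to $v$ if $\xi_c-d(v,c)\ge\phi(v)-1-\beta$. Conditioning on the other shifts shows that this has probability at most $\gamma^{1+\beta}\mb P(c(v)=c)$. So the expected number of vertices close to $v$ is at most $\gamma^{1+\beta}\le\Delta/4$. By Markov's inequality we can fix shifts at most $R$ such that at least $N/2$ vertices have at most $\Delta$ close vertices.

Among these, choose $W$ of size at least $\eps N/20$ on which $\phi$ modulo $2$ lies in an interval of length $\beta$. Then $|\phi(u)-\phi(v)|\le\beta$ for adjacent $u,v\in W$. Partition $W$ according to the pair $(c,j)=(c(v),d(v,c(v)))$, noting that $j\le\xi_c\le R$.

Suppose $v\in W$ equals or is adjacent to a vertex $u$ in the cell $(c,j)$. Then $\xi_c-d(v,c)\le\phi(v)\le\xi_c-j+\beta$, so $d(v,c)\ge j$. This proves (i). Also, $c$ is close to $v$, and $j$ is the integer nearest to $\xi_c-\phi(v)$. This proves (ii).
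\end{proof}

\subsection{Gadgets}

Put $p=\binom{22}2+1$ and $s=\lceil16p/\eps\rceil$, and let $F$ be a large constant in terms of $s$ and $\eps$. A \emph{gadget} is a subgraph on at most $3F$ vertices, $20$ of which are called \emph{terminals}, with the following property. Any disjoint pairs of terminals can be joined by disjoint paths of length at most $s$. Moreover, for any one of these pairs there is $f\in[F,2F]$ such that its path can be replaced by one of length $f$, and also by one of length $f+1$, keeping the paths disjoint. None of the paths has a terminal in its interior.

\begin{lem}\label{gadget}
Every subset $S$ of a cell with $\theta(S)\ge\ell^{\eps/4}$ contains a gadget.
\end{lem}

\begin{proof}
We first find $Y\subset S$ with $|Y|\le\ell$ and $\theta(Y)\ge\ell^{\eps/4}/3$. Rotations are used in a similar way in \cite[Lemma 2.4]{CZZ}. Take $S_0$ from Lemma \ref{expand} and a longest path $P$ in $G[S_0]$. Let $Y$ be the set of last vertices of the paths obtained from $P$ by P\'osa rotations with the first vertex fixed. P\'osa's lemma \cite{Po2} gives $|N[Y]\cap S_0|\le3|Y|$, so $\theta(Y)\ge\ell^{\eps/4}/3$.

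Suppose $|Y|>\ell$. Let $y$ be the first vertex of $P$ that has a neighbour $x\in Y$. No rotation changes $P$ up to $y$, and all of $Y$ lies after $y$. So the rotated path ending at $x$ and the edge $xy$ give a cycle containing $Y$. As $\theta(Y)>3$, the vertices of this cycle induce neither a bipartite graph nor a cycle. So we can add one chord to obtain a non-bipartite graph $H$.

Take a breadth first search tree from the vertex $c$ of Lemma \ref{cells}(i). The lowest common ancestor of $V(H)$ is at the same distance $i\le R$ from all of $V(H)$. Partition $V(H)$ into one branch below this ancestor and the rest. Theorem \ref{tools}(vii) gives a path of length $\ell-2i$ in $H$ between the two parts, and the tree closes it to an $\ell$-cycle. Hence $|Y|\le\ell$.

Now apply Lemma \ref{layer} $p$ times with $\gamma=\ell^{\eps/8p}$, obtaining $Y=Y_0\supset\dots\supset Y_p$. For each $i$, any two vertices of $Y_p$ are joined by an even path of length at most $s$ with interior in $Y_{i-1}\sm Y_i$. Since $\theta(Y_p)\to\infty$, the set $Y_p$ contains a path of length $2F+1$ and $20$ further vertices, which will be the terminals.

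Use $i=1$ to close this path to an odd cycle, of length $2f_0+1$ say. Choose vertices $x',y'$ at distance $f_0$ along the path. The two arcs between them have lengths $f_0$ and $f_0+1$, where $F\le f_0\le F+s$. Join each pair among $x'$, $y'$ and the terminals using its own value of $i>1$. The result is a gadget: the long paths go through $x'$, one of the two arcs, and $y'$.
\end{proof}

Take a maximal family of disjoint gadgets, each inside a cell, and let $W'$ be the uncovered part of $W$. By Lemma \ref{gadget} we can choose independent subsets of the cells with total size at least $|W'|\ell^{-\eps/4}$. Order the cells at random, and keep a chosen vertex $v$ if its own cell is the first cell $S$ with $v\in N[S]$. The kept vertices are independent, so $\alpha(G)\ge|W'|\ell^{-\eps/4}/\Delta$. This gives $|W'|\le4N\ell^{-\eps/4}$. Hence the number of gadgets is $g\ge|W|/6F$.

A \emph{link} is a path of length $1$ or $2$, all of whose vertices are terminals, with ends in different gadgets. A family of vertex-disjoint links defines a multigraph on the gadgets, of maximum degree at most $20$. Put $m=\lfloor\eps\ell/100s\rfloor$.

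\begin{lem}\label{trail}
Such a multigraph has no closed trail with length in $[m,20m]$, and no trail of length $m$ whose gadgets all lie in one cell.
\end{lem}

\begin{proof}
Given such a trail, join its consecutive links by short paths in the gadgets. In the first case we obtain a cycle. In the second we obtain a path with both ends in the cell. All its vertices are at distance at least $j$ from $c$, in the notation of Lemma \ref{cells}(i), so we can close it with at most $2R$ edges through vertices nearer to $c$. In both cases the cycle has length at most $20m(s+2)+2R\le\ell-\eps\ell/3$, and passes through at least $m/20$ gadgets.

Switch these gadgets one at a time to a path of length $f$. Each switch adds between $F-s$ and $2F$ to the length, and $(F-s)m/20>\ell$ for large $F$. Stop just before the length would exceed $\ell$. The shortfall is less than $2F$, and more than $2F$ gadgets have been switched since $\ell$ is large. Changing $f$ to $f+1$ in the right number of them gives an $\ell$-cycle.
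\end{proof}

\subsection{Merging gadgets}

\begin{proof}[Proof of Proposition \ref{dense}]
We build a family of disjoint links in two phases. Call a set of gadgets \emph{solid} if it induces a multigraph with two edge-disjoint spanning trees; a single gadget is solid. The union of two intersecting solid sets is solid.

In the first phase, the \emph{clusters} are the maximal solid sets. While possible, add a link on unused terminals whose ends are in the same cell but in different clusters. The multigraph remains a union of two forests. Otherwise, by Theorem \ref{trees}, some set $Z$ containing both ends of the new link already spanned $2|Z|-2$ edges, and so was solid. Thus at most $2g$ links are added. Each cluster lies in a cell, and has fewer than $m$ gadgets by Theorem \ref{trees} and Lemma \ref{trail}.

In the second phase, whenever two clusters are joined by two disjoint edges on unused terminals, add these edges as links and merge just these two clusters. The union is solid and has fewer than $2m$ gadgets, so it has a spanning closed trail of length at most $20m$. By Lemma \ref{trail}, it again has fewer than $m$ gadgets. There are at most $g$ such steps.

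At most $6g+4g$ terminals have been used, so the set $A$ of unused terminals has $|A|\ge10g\ge\eps N/12F$. The clusters divide $A$ into \emph{parts} of size at most $20m\le\ell$. Because the first phase stopped, each $v\in A$ has neighbours in $A$ in at most one first-phase cluster of each cell. So $v$ has neighbours in at most $\Delta$ parts.

Because the second phase stopped, the edges between any two parts form a star. Charge each such edge to its leaf. Each vertex is charged at most $\Delta$ times, so at most $\Delta|A|$ edges join different parts.

Put $\tau=\lfloor\theta(G)|A|/5N\rfloor$, and note that $\tau\ge4\Delta$. It suffices to find a subset of a part with ratio more than $\tau$. If there is none, we can greedily cover at least half of each part by $\tau$ disjoint independent sets, possibly empty. Choose one of these sets at random in each part, and delete an end of every edge among the chosen vertices. Taking expectations gives
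\[
\alpha(G)\ge\frac{|A|}{2\tau}-\frac{\Delta|A|}{\tau^2}\ge\frac{|A|}{4\tau}>\frac N{\theta(G)},
\]
a contradiction.
\end{proof}

\section{Stability}\label{sec:stab}

Call a vertex set $Q$ an \emph{almost clique} if $|Q|<\ell$ and $\delta(G[Q])\ge0.95\ell$. The aim of this section is to show that, without almost cliques, there is room to spare in \eqref{eq}.

\begin{lem}\label{stab}
There is $c>0$ such that the following holds for large $\ell$. If $G$ is $C_\ell$-free, has $N\le(c\ell)^{\ell/3}$ vertices, and has no almost clique, then $\alpha(G)\ge1.001N/\ell$.
\end{lem}

We introduce hubs in the first subsection, show in the second that they cannot be joined by many stars, and prove the lemma in the third.

\subsection{Hubs}

An \emph{$a$-hub} is a set $Q$ such that $\alpha(Q)\le a$ and $G[Q]$ is $10a$-connected. An induced path in an $a$-hub has at most $2a$ vertices.

\begin{lem}\label{hub}
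If $Q$ is an $a$-hub and $|Q|$ is large in terms of $a$, then any two vertices $x,y\in Q$ are joined in $G[Q]$ by a path of each length in $[4a,|Q|-1]$.
\end{lem}

\begin{proof}
By Ramsey's theorem, $Q\sm\{x,y\}$ contains a clique $J$ of size $2a+2$. Fix distinct $u,w\in J$. Take a shortest $xu$-path $P$ in $G[Q]$ avoiding $y$ and $J\sm\{u\}$; it has at most $2a$ vertices. Deleting $P$ and $J\sm\{w\}$ leaves a $6a$-connected graph, which has a Hamilton $wy$-path by Theorem \ref{tools}(iv).

While this path has more than $2a$ vertices, a chord among its first $2a+1$ vertices shortens it by between $1$ and $2a-1$. The clique $J$ has $uw$-paths of all lengths in $[1,2a+1]$, which fill the gaps. Combining these paths with $P$ gives all the required lengths.
\end{proof}

\subsection{Stars between hubs}

\begin{lem}\label{stars}
Given $a\in\mb N$ and $b,\beta>0$ there is $c>0$ such that the following holds for large $\ell$. Let $G$ have $N\le(c\ell)^{\ell/3}$ vertices. Let $\mc Q$ be a nonempty family of disjoint $a$-hubs of size at least $b\ell$. Let $X$ be a set of vertices in these hubs, and $Y$ a set of vertices outside them. Suppose each $x\in X$ is assigned a neighbour $y(x)\in Y$, injectively on each hub. If $|X|\ge\beta\ell(|\mc Q|+|Y|)$, then $G$ contains $C_\ell$.
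\end{lem}

\begin{proof}
Put $d=\lfloor\beta\ell/2a\rfloor$. Repeatedly delete any $x\in X$ with fewer than $d$ neighbours in $X$ in its own hub, and any $y\in Y$ with fewer than $d$ preimages, together with those preimages. The vertices of a hub deleted by the first rule span a $d$-colourable graph, so there are at most $ad$ of them. Hence some of $X$ survives, and we may assume that neither rule applies.

Let $h(v)$ be the distance in $G$ from a fixed vertex of $Y$, and let $Y_j=\{y\in Y:h(y)\le j\}$. Let $K$ be large in terms of $a$ and $b$, and put $\gamma=d/K$. For small $c$ we have $\gamma^{2(\ell/2-K)/3}>N$. So some $j\le\ell/2-K$ satisfies $|Y_{j+3}|\le\gamma^2|Y_j|$.

Let $\mc Q'$ consist of the hubs containing some $x$ with $y(x)\in Y_j$. Form a bipartite graph $\Gamma$ on $\mc Q'$ and $Y_{j+3}$ by joining $Q$ to $y(x)$ for $x\in X\cap Q$. Every vertex of $Y_j$ has degree at least $d$. So does every $Q\in\mc Q'$, since if $y(x)\in Y_j$, then $y(x')\in Y_{j+3}$ for each neighbour $x'\in X\cap Q$ of $x$. Either $|\mc Q'|\le\gamma|Y_j|$ or $|Y_{j+3}|\le\gamma|\mc Q'|$. In both cases $\Gamma$ has a subgraph of average degree at least $d/\gamma=K$.

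Put $h(Q)=\min_{v\in Q}h(v)$. Every edge $Qy$ has $-1\le h(y)-h(Q)\le2a$. By averaging, $\Gamma$ has a subgraph of average degree at least $K/(2a+2)$ in which $h$ is constant on each side. By Theorem \ref{tools}(ii), this subgraph has a path with $k=\lceil2/b\rceil$ interior hubs and both ends on the side where $h$ is smaller (either side if they are equal).

Turn this into a path of $G$, crossing each interior hub by a path of length $4a$. If the ends are hubs, extend it by fewer than $2a$ edges in each of them to a vertex minimising $h$. Now $h$ takes its least value on the path at both ends. So shortest paths to the root close it to a cycle of length at most $2(j+3)+10ak\le\ell$. By Lemma \ref{hub} we can lengthen the cycle one edge at a time inside the $k$ hubs. As $k(b\ell-1)\ge\ell$, we reach length $\ell$.
\end{proof}

\subsection{Proof of stability}

\begin{proof}[Proof of Lemma \ref{stab}]
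Suppose $\alpha(G)<1.001N/\ell$, and put $\eta=10^{-4}$. Every set of at least $\eta N$ vertices has ratio at least $\eta\ell/2$. By Proposition \ref{dense} with $\eps=1/10$, it has a subset of size at most $\ell$ and ratio at least $\eta\ell/2K$. By Theorem \ref{tools}(i) and (iii), it therefore contains a \emph{piece}: a $b\ell$-connected induced subgraph with independence number at most $a_0$. Here $b$ and $a_0$ are absolute constants. Choose disjoint pieces covering all but $\eta N$ vertices.

Put $k=\lceil1/b\rceil$ and $a=ka_0$. Call two pieces adjacent if there is a matching of size $10a$ between them. The union of a connected family of at most $k$ pieces is an $a$-hub. By Lemma \ref{hub}, applied to the ends of an edge, it has fewer than $\ell$ vertices. So every component has fewer than $k$ pieces, and forms an $a$-hub with size in $[b\ell,\ell)$.

Between two of these hubs there is no matching of size $\tau=10ak^2$. By K\"onig's theorem, the edges between them have a vertex cover of size less than $\tau$. Direct each edge towards an end in this cover. Then every vertex has fewer than $\tau$ out-neighbours in each other hub.

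Put $d=\lfloor\eta\ell/\tau\rfloor$. A \emph{star} consists of a centre and $d$ of its out-neighbours, lying in distinct hubs. Take a maximal family of stars with distinct centres and disjoint sets of leaves.

Suppose there are at least $\eta N$ leaves. Colour the hubs red or blue at random. For some colouring, at least $\eta N/4$ leaves lie in red hubs and have their centres in blue hubs. There are at most $N/b\ell$ hubs and at most $N/d$ centres. So Lemma \ref{stars}, applied to the red hubs, gives an $\ell$-cycle. Hence there are fewer than $\eta N$ leaves, and fewer than $\eta N$ centres.

Delete the leaves, the centres, and the vertices outside the hubs. At least $(1-3\eta)N$ vertices remain. By maximality, each has out-degree at most $d\tau\le\eta\ell$ among them.

What remains of a hub has $v<\ell$ vertices and no almost clique. So it can be ordered with fewer than $0.95\ell$ earlier neighbours at each vertex. Its average degree is therefore at most
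\[
\frac2v\int_0^v\min(x,0.95\ell)\,dx\le0.9975\ell.
\]
Tur\'an's theorem now gives $\alpha(G)\ge(1-3\eta)N/(0.9977\ell+1)\ge1.001N/\ell$, a contradiction.
\end{proof}

\section{The upper bound}\label{sec:up}

Throughout this section $c$ is small, $\ell$ is large, and $G$ is a $C_\ell$-free graph on $N\le(c\ell)^{\ell/3}$ vertices. We will show that $\alpha(G)\ge N/(\ell-1)$. We first enlarge the almost cliques by absorbing paths. We then find large subsets of them with few edges between different subsets, and finally choose one vertex from each.

\subsection{Absorbing paths}

A path \emph{attaches} to distinct vertices $x,x'$ outside it if one end is adjacent to $x$ and the other to $x'$. We allow paths with a single vertex. The next lemma adapts the absorption in \cite[Section 6]{KLS}.

\begin{lem}\label{absorb}
For every almost clique $Q$ there are sets $Q^\circ\subset Q\subset\overline Q$ with $|\overline Q|<\ell$ and $|\overline Q\sm Q^\circ|\le0.15\ell$, such that no path on at most three vertices outside $\overline Q$ attaches to two vertices of $Q^\circ$.
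\end{lem}

\begin{proof}
Start with $Q^\circ=\overline Q=Q$. While there is such a path, add it to $\overline Q$ and remove its two attachments from $Q^\circ$.

Suppose $|\overline Q|$ first reaches at least $\ell$ after $k$ paths have been added. Delete at most two vertices of $Q^\circ$ to make $|\overline Q|=\ell$. What remains of $Q$ has at most $\ell-k$ vertices and minimum degree at least $\ell/2$. Add the $k$ pairs of attachments as edges. Theorem \ref{tools}(v) gives a Hamilton cycle through these edges, and replacing them by the paths gives $C_\ell$.

So the process stops with $|\overline Q|<\ell$. At most $0.05\ell$ vertices have been added, using at most $0.1\ell$ attachments.
\end{proof}

Fix these sets for every almost clique. Choose a family $\mc Q$ of almost cliques, not necessarily disjoint, that minimises $0.95\ell|\mc Q|+|R|$, where $R=V(G)\sm\bigcup_{Q\in\mc Q}\overline Q$. Then $R$ contains no almost clique. Also, for each $Q\in\mc Q$, at least $0.95\ell$ vertices of $\overline Q$ lie in no other $\overline{Q'}$ with $Q'\in\mc Q$. Let $T_Q$ be the set of these vertices in $Q^\circ$. The sets $T_Q$ are disjoint and have size at least $0.8\ell$. Each vertex of $T_Q$ is adjacent to all but at most $0.05\ell$ vertices of $T_Q$.

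\begin{lem}\label{twoedges}
No cycle of length at most $\ell$ has edges inside two different sets $T_Q$.
\end{lem}

\begin{proof}
If such a cycle is shorter than $\ell$, it has fewer than $\ell/2$ vertices in one of the two sets. The ends of its edge in that set have at least $0.7\ell$ common neighbours there, so we can insert one of them. Repeating this gives $C_\ell$.
\end{proof}

\subsection{Separating the almost cliques}

Call $x\in T_Q$ and $y\in V(G)\sm\overline Q$ \emph{partners} if they are adjacent. By Lemma \ref{absorb}, each such $y$ has at most one partner in $T_Q$. Put $d=\lfloor10^{-4}\ell\rfloor$.

\begin{lem}\label{separate}
There are sets $B_Q\subset T_Q$ with $|B_Q|\ge0.7\ell$ such that every vertex $y$ has a neighbour in $B_Q$ for at most $d$ of the $Q\in\mc Q$ with $y\notin\overline Q$.
\end{lem}

\begin{proof}
Start with $X=\bigcup_QT_Q$ and $Y=V(G)$. In this proof a partner pair is always read with $x\in X$ and $y\in Y$ in the roles above. Apply the following rules for as long as possible.
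\begin{itemize}
\item Remove from $Y$ a vertex with at most $d$ partners in $X$.
\item Remove from $X$ a vertex with no partner in $Y$, and call it \emph{safe}.
\item If $0<|X\cap T_Q|\le0.1\ell$, remove $X\cap T_Q$ from $X$.
\end{itemize}
Suppose $X$ becomes empty, so that $Y$ does too. Let $B_Q$ be the set of safe vertices of $T_Q$. Then $|B_Q|\ge0.7\ell$. All safe partners of a vertex $y$ were still in $X$ when $y$ left $Y$, so there are at most $d$ of them, as required.

Suppose instead that the process stops with $X$ nonempty. We build a rooted tree of depth $3\lfloor\ell/6\rfloor$ whose nodes are labelled by vertices of $G$. The nodes are \emph{entries}, \emph{exits} and \emph{centres}, and the root is an entry labelled by any vertex of $X$.
\begin{itemize}
\item An entry with label in $T_Q$ has $d$ children, which are exits, labelled by distinct neighbours of that label in $X\cap T_Q$.
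\item An exit labelled $x$ has one child, a centre, labelled by a partner $y\in Y$ of $x$.
\item This centre has $d$ children, which are entries, labelled by distinct partners of $y$ in $X\sm\{x\}$.
\end{itemize}
These choices exist because no rule applies. The tree has $d^{2\lfloor\ell/6\rfloor}>N$ leaves, so two nodes have the same label. Choose such a pair at minimum distance. Nodes at distance $1$ or $2$ have different labels by construction. So the labels on the path between our pair form a cycle of length at most $\ell$.

Call an edge of the tree \emph{inner} if it joins an entry to an exit, and \emph{outer} otherwise. The inner edges form disjoint stars about the entries, and the outer edges form disjoint stars about the centres. So our path alternates between inner and outer segments of length at most $2$, and has at least one inner segment. An outer segment between two inner segments joins two partners of a centre, which lie in different sets $T_Q$. By Lemma \ref{twoedges}, there is therefore exactly one inner segment.

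Let this segment join $x,x'\in T_Q$. The remaining nodes of the path are centres next to $x$ or $x'$, and nodes with labels in other sets $T_{Q'}$. All their labels lie outside $\overline Q$. There are at most two such nodes on each side, and the two ends of the path have the same label. So these labels form a path on at most three vertices outside $\overline Q$ that attaches to $x$ and $x'$. This contradicts Lemma \ref{absorb}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Take the sets $B_Q$ from Lemma \ref{separate}. The edges between different sets $B_Q$ form a graph of maximum degree at most $d$. If $e_Q$ is the number of edges between $B_Q$ and $R$, then $\sum_Qe_Q\le d|R|$.

At least half of the vertices of $B_Q$ have at most $2e_Q/|B_Q|\le3e_Q/\ell$ neighbours in $R$. As $0.35\ell\ge2d$, Theorem \ref{tools}(vi) gives an independent set $I$ containing one such vertex from each $B_Q$. It has at most $3d|R|/\ell\le0.0003|R|$ neighbours in $R$. Applying Lemma \ref{stab} to $R\sm N[I]$, we obtain
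\[
\alpha(G)\ge|\mc Q|+\frac{1.001\cdot0.9997\,|R|}{\ell}\ge|\mc Q|+\frac{|R|}{\ell-1}\ge\frac N{\ell-1}.
\]

If $n\le(c\ell/2)^{\ell/3}$ and $\ell$ is large, this applies with $N=(\ell-1)(n-1)+1$ and gives $\alpha(G)\ge n$. Decreasing the constant further makes the statement vacuous for the remaining values of $\ell$. The last assertion of the theorem follows because $\ell\ge(3+\eps)L$ implies $\frac\ell3\log(c\ell)\ge\log n$ for large $n$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

The main remaining problem is the asymptotic length from which \eqref{eq} holds, which we have placed between $(2-o(1))L$ and $(3+o(1))L$. The gap seems tied to the girth problem, as suggested in \cite{KLS}.

In the graphs of Section \ref{sec:two}, crossing a block $N[R_w]$ takes two steps, and no two blocks $Q_v$ meet. So their balls of radius $j$ have at most $\ell^{(2/3+o(1))j+O(1)}$ vertices, and the growth rate in Lemmas \ref{stars} and \ref{separate} is essentially best possible. To lower the constant $3$, one must show that such graphs are always far larger than their balls of radius $\ell/2$. To attain it with such graphs, one would need $\Gamma$ to have girth $(2-o(1))\log_q|V(\Gamma)|$, asymptotically matching the Moore bound. The classical constant $4/3$ of \cite{LPS} has only recently been exceeded, also by arithmetic constructions (see \cite{Girth}), and such graphs may improve Theorem \ref{even}.

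Erd\H os, Faudree, Rousseau and Schelp also asked for the minimum of $r(C_\ell,K_n)$ over $\ell$. By \eqref{kls} and Theorems \ref{main} and \ref{even}, it lies between $(3/2-o(1))nL$ and $(3+o(1))nL$.

For fixed odd $\ell$, the exponent of $r(C_\ell,K_n)$ now lies between $1+2/\ell$ and $1+2/(\ell-1)$. Theorem \ref{odd} relies on parity, and we have no analogue of it for even cycles.

\begin{thebibliography}{99}\small
\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, A note on Ramsey numbers, \emph{J. Combin. Theory Ser. A} 29 (1980).
\bibitem{Alon} N. Alon, Explicit Ramsey graphs and orthonormal labelings, \emph{Electron. J. Combin.} 1 (1994).
\bibitem{AR} N. Alon and V. R\"odl, Sharp bounds for some multicolor Ramsey numbers, \emph{Combinatorica} 25 (2005).
\bibitem{BR} A. I. Badulescu and Ph. Roche, Global Jacquet--Langlands correspondence for division algebras in characteristic $p$, \emph{IMRN} (2017); arXiv:1302.5289.
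\bibitem{BE} J. A. Bondy and P. Erd\H os, Ramsey numbers for cycles in graphs, \emph{J. Combin. Theory Ser. B} 14 (1973).
\bibitem{CJMPS} M. Campos, M. Jenssen, M. Michelen, F. Pfender and J. Sahasrabudhe, A polynomial improvement for the odd cycle-complete Ramsey numbers, arXiv:2511.10641.
\bibitem{CS} D. Cartwright and T. Steger, A family of $\tilde A_n$-groups, \emph{Israel J. Math.} 103 (1998).
\bibitem{CZZ} Y. Chen, Y. Zhang and Y. Zhang, A short proof of the cycle--clique Ramsey conjecture, arXiv:2612.30807.
\bibitem{CGFS} F. Chung, R. Graham, P. Frankl and J. Shearer, Some intersection theorems for ordered sets and graphs, \emph{J. Combin. Theory Ser. A} 43 (1986).
\bibitem{CE} V. Chv\'atal and P. Erd\H os, A note on Hamiltonian circuits, \emph{Discrete Math.} 2 (1972).
\bibitem{CMMV} D. Conlon, S. Mattheus, D. Mubayi and J. Verstra\"ete, Ramsey numbers and the Zarankiewicz problem, \emph{Bull. London Math. Soc.} 56 (2024).
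\bibitem{EFRS} P. Erd\H os, R. Faudree, C. Rousseau and R. Schelp, On cycle-complete graph Ramsey numbers, \emph{J. Graph Theory} 2 (1978).
\bibitem{EG} P. Erd\H os and T. Gallai, On maximal paths and circuits of graphs, \emph{Acta Math. Acad. Sci. Hungar.} 10 (1959).
\bibitem{Girth} \emph{Girth above the $4/3$ benchmark for regular graphs of every fixed degree $d\ge3$}, arXiv:2612.47368.
\bibitem{Hax} P. Haxell, A note on vertex list colouring, \emph{Combin. Probab. Comput.} 10 (2001).
\bibitem{HLMRZ} J.-T. Hsieh, A. Lubotzky, S. Mohanty, A. Reiner and R. Y. Zhang, Explicit lossless vertex expanders, arXiv:2504.15087.
\bibitem{Jae} F. Jaeger, A note on sub-Eulerian graphs, \emph{J. Graph Theory} 3 (1979).
\bibitem{KLS} P. Keevash, E. Long and J. Skokan, Cycle-complete Ramsey numbers, \emph{IMRN} (2021), 275--300.
\bibitem{Kim} J. H. Kim, The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$, \emph{Random Structures Algorithms} 7 (1995).
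\bibitem{KW} P. Kuang and Y. Wang, An optimal bound for Ramsey goodness of cycles, arXiv:2607.26956.
\bibitem{Laf} L. Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, \emph{Invent. Math.} 147 (2002).
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs, \emph{Combinatorica} 8 (1988).
\bibitem{LSV} A. Lubotzky, B. Samuels and U. Vishne, Ramanujan complexes of type $\tilde A_d$, \emph{Israel J. Math.} 149 (2005).
\bibitem{Mad} W. Mader, Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte, \emph{Abh. Math. Sem. Univ. Hamburg} 37 (1972).
\bibitem{MPX} G. Miller, R. Peng and S. C. Xu, Parallel graph decompositions using random shifts, \emph{Proc. SPAA} (2013).
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, Le spectre r\'esiduel de $GL(n)$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 22 (1989).
\bibitem{MV} D. Mubayi and J. Verstra\"ete, A note on pseudorandom Ramsey graphs, \emph{J. Eur. Math. Soc.} 26 (2024).
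\bibitem{NW} C. St. J. A. Nash-Williams, Decomposition of finite graphs into forests, \emph{J. London Math. Soc.} 39 (1964).
\bibitem{Nik} V. Nikiforov, The cycle-complete graph Ramsey numbers, \emph{Combin. Probab. Comput.} 14 (2005).
\bibitem{OAI} OpenAI, Cycle--clique Ramsey numbers, preprint, September 2026, github.com/openai/math.
\bibitem{Po1} L. P\'osa, On the circuits of finite graphs, \emph{Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.} 8 (1963).
\bibitem{Po2} L. P\'osa, Hamiltonian circuits in random graphs, \emph{Discrete Math.} 14 (1976).
\bibitem{Ver} J. Verstra\"ete, On arithmetic progressions of cycle lengths in graphs, \emph{Combin. Probab. Comput.} 9 (2000).
\end{thebibliography}

\end{document}
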